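\documentclass[11pt,leqno]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,epigraph,hyperref}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{Defi}[equation]{Definition}
\newtheorem{rem}[equation]{Remark}
\newtheorem{ex}[equation]{Example}
\numberwithin{equation}{section}
\counterwithin*{paragraph}{section}
\renewcommand{\theparagraph}{\Alph{paragraph}.}

\def\on{\operatorname}
\def\k{\mathbf k}
\def\gen{\mathfrak g}
\def\nen{\mathfrak n}
\def\hen{\mathfrak h}
\def\Ac{\mathcal A}
\def\Kc{\mathcal K}
\def\Pc{\mathcal P}
\def\Tc{\mathcal T}
\def\Xc{\mathcal X}
\def\Yc{\mathcal Y}
\def\Hom{\on{Hom}}
\def\Mod{\on{Mod}}
\def\Perf{\on{Perf}}
\def\Cat{\on{Cat}}
\def\Rep{\on{2Rep}}
\def\Id{\on{Id}}
\def\gr{\on{gr}}
\def\tr{\on{tr}}
\def\wt{\on{wt}}
\def\lra{\longrightarrow}
\def\wh{\widehat}
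\def\eps{\varepsilon}
\def\be{\begin{equation}}
\def\ee{\end{equation}}
\def\Proof{\noindent{\sl Proof: }}

\title{Bruhat filtrations and tensor products of 2-representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\setlength{\epigraphwidth}{0.45\textwidth}
\epigraph{Sind es zwei, die sich erlesen,\\ da\ss\ man sie als eines kennt?}{Goethe, {\em Gingo biloba}}

\begin{abstract}
For a symmetrizable Kac-Moody algebra $\gen$ with negative part $\nen$, we construct a tensor product of derived 2-representations of $\nen$. It is associative and unital up to coherent homotopy, and it categorifies the coproduct of the quantum group. We prove that it preserves the class of 2-representations of $\gen$ with nilpotent dots. The construction uses the Bruhat order on contingency matrices, which governs the compatibility of parabolic induction with parabolic restriction.
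\end{abstract}

\tableofcontents

\addtocounter{section}{-1}

\section{Introduction}

\paragraph{} Let $\gen$ be a symmetrizable Kac-Moody algebra with negative part $\nen$. The algebra $U_q(\nen)$ is categorified by the monoidal category $\Ac$ of Khovanov, Lauda and Rouquier \cite{KL,R}. The product becomes parabolic induction, and the coproduct becomes parabolic restriction. A category with an action of $\Ac$ is called a {\em 2-representation} of $\nen$. It is a 2-representation of $\gen$ if certain natural transformations are invertible \cite{CR,R}.

A coproduct allows one to tensor modules. The program of Crane and Frenkel \cite{CF} asks for the same operation on 2-representations. Our main result, Theorem \ref{thm:main}, provides it. For every $\gen$, the derived 2-representations of $\nen$ form a monoidal $\infty$-category. The product $V\otimes V'$ is glued from the naive products $V_\mu\boxtimes V'_\nu$ of the weight categories, by means of a categorical quasi-$R$-matrix. If $V$ and $V'$ are 2-representations of $\gen$ with nilpotent dots, then so is $V\otimes V'$.

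\paragraph{} Our starting point is the work of Kapranov and Schechtman \cite{KS} on perverse sheaves on $W\backslash\hen$. For symmetric groups, their mixed Bruhat sheaves are diagrams labelled by contingency matrices, and a graded bialgebra gives such a diagram \cite[\S 8A]{KS}. The bialgebra axiom becomes their axiom (MBS2), which writes restriction after induction as a sum over Bruhat orbits. In \cite[\S 8C]{KS} they propose a categorical version, in which this sum is replaced by a filtration along the Bruhat order. Dyckerhoff and Wedrich \cite{DW} realized this for singular Soergel bimodules. For $\Ac$, the filtration is the Mackey filtration.

The Mackey filtration does not split. So restriction is not a monoidal functor, and it gives no action of $\Ac$ on $V\boxtimes V'$. The question is whether a bialgebra in this filtered sense still has a tensor product of modules. We show that $\Ac$ does.

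\paragraph{} We use the two ends of the Bruhat order in different ways. The upper triangular contingency matrices form a closed set. They define categories $\Ac^{[n]}$, which turn out to be the tensor powers of the regular 2-representation. The open Bruhat orbit gives a second adjunction between induction and restriction.

The two are combined in the notion of a {\em Bruhat functor}, whose axioms resemble those of a mixed Bruhat sheaf. Bruhat functors can be composed and placed side by side. A Bruhat functor from $\Ac$ to $\Ac^{[n]}$ is the same as a module over $\Ac^{[n]}$, so these modules form an operad. This operad consists of ordinary exact categories. For this reason no higher homotopy has to be constructed by hand.

\paragraph{} The existence of a tensor product was announced by Rouquier, see \cite{R} and the introductions to \cite{MR,M1}. The idea of gluing $V\otimes V'$ along a transformation between the actions on the two factors is due to him. To our knowledge, a construction and proof in general type have not appeared.

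Manion and Rouquier \cite{MR} treat the positive half of $\mathfrak{gl}(1|1)$. For $\mathfrak{sl}_2$, McMillan \cite{M1,M2} constructs the product with the vector 2-representation, and Ebert and Rouquier \cite{ER} compute the product of the regular and the vector ones. Webster \cite{W}, following Zheng \cite{Z}, categorifies tensor products of simple modules, and Losev and Webster \cite{LW} characterize these categories by a standard filtration. Their constructions are not operations on arbitrary 2-representations. Our $\Ac^{[n]}$ can be seen as Webster's diagram categories, with red strands that can be crossed in one direction only. A braided monoidal structure on Soergel bimodules of type $A$ is constructed in \cite{LMGRSW}.

We do not construct a braiding, and we do not prove a comparison with Webster's categories. See Section \ref{sec:further}.

\paragraph{} Section \ref{sec:cont} introduces the categories $\Ac^{[n]}$, and Section \ref{sec:main} states the main result. Section \ref{sec:open} studies the open Bruhat orbit. In Section \ref{sec:BF} we construct the operad of Bruhat functors, and in Section \ref{sec:tensor} we deduce the monoidal structure. The Kac-Moody relations are proved in Section \ref{sec:KM}. The Appendix contains the formal facts about stable categories that we use.

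\section{Contingency matrices and the categories $\Ac^{[n]}$}\label{sec:cont}

\paragraph{Notation.} We fix the following data.

\vskip .2cm

$\k$ is a field.

\vskip .2cm

$\Lambda$ is a weight lattice of $\gen$, with linearly independent simple roots $\alpha_i$, $i\in I$, coroots $h_i$ and invariant form $(\,,\,)$. We put $a_{ij}=\langle h_i,\alpha_j\rangle$ and $\Gamma=\sum\mathbb Z_{\ge0}\alpha_i$. We write $\mu\le\nu$ if $\nu-\mu\in\Gamma$.

\vskip .2cm

$Q_{ij}(x,y)=Q_{ji}(y,x)$ are the usual homogeneous polynomials. Thus $Q_{ii}=0$. For $i\neq j$, the polynomial $Q_{ij}$ is a nonzero multiple of $x^{-a_{ij}}$, plus terms which have lower degree in $x$ and are divisible by $y$.

\vskip .2cm

$\Ac$ is the strict monoidal $\k$-linear category whose objects are words in $I$. Its morphisms are generated by the {\em dots} $x:i\to i$ and the {\em crossings} $\psi:ij\to ji$. The relations, on the words $ij$ and $ijl$ respectively, are
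\[
\begin{gathered}
\psi^2=Q_{ij}(x_1,x_2),\qquad \psi x_1-x_2\psi=x_1\psi-\psi x_2=\delta_{ij},\\
\psi_1\psi_2\psi_1-\psi_2\psi_1\psi_2=\delta_{il}\,\frac{Q_{ij}(x_1,x_2)-Q_{ij}(x_3,x_2)}{x_1-x_3}.
\end{gathered}
\]
For a word $u$ we denote by $|u|\in\Gamma$ the sum of the corresponding roots. The words with $|u|=\gamma$ form the subcategory $\Ac(\gamma)$. By $\psi_{u,v}:uv\to vu$ we denote the crossing of two words.

\vskip .2cm

$\Mod(\Xc)$ is the category of contravariant $\k$-linear functors from a $\k$-linear category $\Xc$ to vector spaces. An object of $\Xc$ is identified with the module it represents. We write $\int^c$ for the tensor product over $\Ac$ in the variable $c$, and $M[x]$ for $M\otimes\k[x]$.

\paragraph{The Mackey filtration.} Choose a reduced expression for each permutation $w$, and let $\psi_w$ be the corresponding product of crossings. The basis theorem \cite{KL,R} says that the $\psi_wx_1^{a_1}\cdots x_k^{a_k}$, with $w$ taking $u$ to $u'$, form a basis of $\Hom(u,u')$. Any product of crossings and dots is a combination of basis elements whose permutations are subproducts of these crossings.

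Suppose that $u$ and $u'$ are cut into consecutive blocks. Then $w$ has a {\em contingency matrix}, whose $(s,t)$ entry counts the strands going from the $s$th block of $u$ to the $t$th block of $u'$. These matrices label double cosets, and so carry the Bruhat order. The basis elements with matrices in a given lower set span a subspace which is independent of the choices. It is stable under morphisms acting inside the blocks.

For two blocks on each side, $u=u_1u_2$ and $u'=u'_1u'_2$, the matrices are ordered by the number of strands from $u_1$ to $u_2'$. The Mackey theorem \cite[Prop. 2.18]{KL} is a consequence of the basis theorem. It identifies the associated graded of $\Hom(u_1u_2,u'_1u'_2)$, naturally in the four words, with
\be\label{eq:mackey}
\int^{p,q,r,s}\Hom(u_1,pq)\otimes\Hom(u_2,rs)\otimes\Hom(pr,u'_1)\otimes\Hom(qs,u'_2).
\ee
The identification is given by composing through $1_p\otimes\psi_{q,r}\otimes1_s$.

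\paragraph{Triangular matrices.} Let $\Xc,\Yc$ be $\k$-linear categories, each with commuting strict left and right actions of $\Ac$. The category $\Xc|\Yc$ has objects $m|n$, for $m\in\Xc$ and $n\in\Yc$, and
\be\label{eq:bar}
\Hom(m|n,\,m'|n')=\int^c\Hom(m,m'c)\otimes\Hom(cn,n').
\ee
Composition concatenates the words $c$. A module over $\Xc|\Yc$ is the same as a module $M$ over $\Xc\otimes\Yc$ together with maps
\[
\theta_c:M(m,cn)\lra M(mc,n),\qquad \theta_\emptyset=\Id,\quad \theta_{cd}=\theta_d\theta_c,
\]
natural in $m,c,n$. The category $\Ac$ acts on $\Xc|\Yc$ at the two outer ends. The description of modules shows that the operation $|$ is associative. We put
\[
\Ac^{[n]}=\Ac|\cdots|\Ac\qquad(n\ge1\text{ factors}).
\]
Its objects are words cut into $n$ blocks, which may be empty.

\begin{lem}\label{lem:basis}
Forgetting the bars embeds each $\Hom$-space of $\Ac^{[n]}$ into that of $\Ac$. The image is spanned by the basis elements with upper triangular contingency matrix.
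\end{lem}

\Proof The number of strands going from positions $>a$ to positions $\le b$ is monotone for the Bruhat order. So the upper triangular matrices form a lower set. Now use induction on $n$, applying \eqref{eq:bar} to $\Ac|\Ac^{[n-1]}$. As a functor of $(m',c)$, the space $\Hom(m,m'c)$ is free on the shuffles. Hence \eqref{eq:bar} has a basis formed by a shuffle, followed by a basis element on the first block and a basis element of $\Ac^{[n-1]}$. These products are reduced, and each triangular permutation occurs once. \qed

\vskip .2cm

Let $m\in\Ac^{[n]}$ and let $S$ be a subset of its letters. We denote by $m_S$ the word formed by these letters, and by $m\setminus S\in\Ac^{[n]}$ the result of deleting them. We have the shuffles $D_S:m\to(m\setminus S)m_S$ and $D'_S:m_S(m\setminus S)\to m$. Lemma \ref{lem:basis} gives, for $u\in\Ac^{[n]}$ and $c\in\Ac$,
\be\label{eq:shuffle}
\begin{gathered}
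\Hom(m,uc)=\bigoplus_S\bigl(\Hom(m\setminus S,u)\otimes\Hom(m_S,c)\bigr)\circ D_S,\\
\Hom(cu,m)=\bigoplus_SD'_S\circ\bigl(\Hom(c,m_S)\otimes\Hom(u,m\setminus S)\bigr).
\end{gathered}
\ee

\paragraph{Induction and restriction.} On $\Mod(\Ac^{[n]})$ we have two restriction functors
\[
(L_cM)(u)=M(cu),\qquad (R_cM)(u)=M(uc).
\]
The induction $F_c$ is the left adjoint of $R_c$, so that $F_c(m)=mc$. By \eqref{eq:shuffle},
\be\label{eq:F}
(F_cM)(m)=\bigoplus_S M(m\setminus S)\otimes\Hom(m_S,c),
\ee
naturally in $M$ and $c$. In particular, $F_c$ is exact. Letting $c$ run over $\Ac(\gamma)$, we get functors $L_\gamma,R_\gamma$ with values in $\Mod(\Ac(\gamma)\otimes\Ac^{[n]})$, and a functor $F_\gamma$ in the opposite direction. By \eqref{eq:shuffle}, $L_\gamma$ preserves finitely generated projectives.

Let $\sigma:F_jR_i\to R_iF_j$ be the mate of $\psi$. Let $\eta:\Id[x]\to R_iF_i$ be the $\k[x]$-linear extension of the unit. In a basis element of $\Hom(ui,mj)$, the last letters of the source and the target either lie on one strand or lie on two strands which cross. Therefore
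\be\label{eq:boson}
(\sigma,\eta):\ F_jR_i\oplus\delta_{ij}\Id[x]\ \buildrel\simeq\over\lra\ R_iF_j.
\ee

A {\em layer} of $\Ac^{[n]}$ is a full subcategory $\Ac(\gamma_1)\otimes\cdots\otimes\Ac(\gamma_n)$. We call a module {\em admissible} if its restriction to $\Ac^{\otimes n}$ is finitely generated projective. We use the same word for modules over $\Ac^{[p]}\otimes\Ac^{[q]}$. Admissible modules over $\Ac^{[n]}$ form an exact category $\Tc_n$, which contains the representable modules by Lemma \ref{lem:basis}.

The existence of nonzero morphisms orders the layers, and each layer has finitely many predecessors. So an admissible module has a finite projective resolution, built one layer at a time. Hence
\[
D^b(\Tc_n)=\Perf(\Ac^{[n]}).
\]

\section{Main result: the tensor product of 2-representations}\label{sec:main}

\paragraph{2-representations.} Let $(\Cat,\boxtimes)$ be the symmetric monoidal $\infty$-category of small, idempotent complete, stable $\k$-linear $\infty$-categories. For $V\in\Cat$ we denote its ind-completion by $\wh V$.

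\begin{Defi}
A {\em 2-representation of $\nen$} is a category $V=\bigoplus_{\mu\in\Lambda}V_\mu$ in $\Cat$ with a right action of $\Ac$, in which a word $c$ acts by functors $F_c:V_\mu\to V_{\mu-|c|}$. These form an $\infty$-category $\Rep(\nen)$.
\end{Defi}

An action on an additive category, or an action by exact functors on an abelian category, gives a 2-representation on the bounded homotopy or derived category. The {\em trivial} 2-representation $\mathbf 1$ is $\Perf(\k)$, placed in weight $0$.

On $\wh V$ the functor $F_c$ has a colimit-preserving right adjoint $E_c$. As above, we have $\sigma:F_jE_i\to E_iF_j$ and $\eta:\Id[x]\to E_iF_i$. We also have the counit $\eps:F_iE_i\to\Id$.

\begin{Defi}
We call $V$ a {\em nilpotent 2-representation of $\gen$} if:
\begin{itemize}
\item[(KM0)] The dot is nilpotent on $F_iv$ for each $v\in V$ and $i\in I$.
\item[(KM1)] For $i\neq j$, the map $\sigma:F_jE_i\to E_iF_j$ is invertible.
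\item[(KM2)] On $\wh V_\mu$, with $n=\langle h_j,\mu\rangle$, the following map is invertible:
\[
\begin{gathered}
(\sigma,\eta,x\eta,\dots,x^{n-1}\eta):F_jE_j\oplus\Id^{\oplus n}\lra E_jF_j\quad\text{if }n\ge0,\\
(\sigma,\eps,\eps x,\dots,\eps x^{-n-1}):F_jE_j\lra E_jF_j\oplus\Id^{\oplus(-n)}\quad\text{if }n\le0.
\end{gathered}
\]
\end{itemize}
A morphism $f$ in $\Rep(\nen)$ is {\em strong} if the mates $fE_i\to E_if$ are invertible.
\end{Defi}

Conditions (KM1-2) are Rouquier's relations \cite{R}, with the roles of $E$ and $F$ exchanged. By \cite{B}, they imply that $E_i$ is also left adjoint to $F_i$, and so it preserves $V$. Condition (KM0) is automatic for graded 2-representations with finite-dimensional $\Hom$-spaces. We do not assume integrability.

\paragraph{The main result.}

\begin{thm}\label{thm:main}
\begin{enumerate}
\item[(a)] The $\infty$-category $\Rep(\nen)$ has a monoidal structure $\otimes$ with unit $\mathbf 1$. It is $\Cat$-linear and preserves colimits in each variable.

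\item[(b)] There is a natural functor $\Delta:V\boxtimes V'\to V\otimes V'$ which embeds each $V_\mu\boxtimes V'_\nu$ fully faithfully into $(V\otimes V')_{\mu+\nu}$. The images generate $V\otimes V'$, and
\[
\Hom\bigl(\Delta(V_\mu\boxtimes V'),\,\Delta(V_{\mu'}\boxtimes V')\bigr)=0\quad\text{unless }\mu'\le\mu.
\]
There are exact triangles, compatible with the dots,
\be\label{eq:coproduct}
\Delta(F_iv\boxtimes v')\lra F_i\Delta(v\boxtimes v')\lra\Delta(v\boxtimes F_iv').
\ee

\item[(c)] Let $\gr:V\otimes V'\to V\boxtimes V'$ be the sum of the projections of this semiorthogonal decomposition. Let $J$ be its right adjoint on ind-objects. Then
\[
\gr J(v\boxtimes v')=\bigoplus_{\gamma\in\Gamma}\ \int^{c\in\Ac(\gamma)}E_cv\boxtimes F_cv',
\]
the tensor products being derived.

\item[(d)] If $V$ and $V'$ are nilpotent 2-representations of $\gen$, then so is $V\otimes V'$. The tensor product of strong morphisms is strong. Thus the nilpotent 2-representations of $\gen$ and their strong morphisms form a monoidal $\infty$-category.
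\end{enumerate}
\end{thm}

The theorem also holds for graded 2-representations, see Remark \ref{rem:graded}. The first term of \eqref{eq:coproduct} is then shifted by $(\alpha_i,\wt v')$. On Grothendieck groups this is the coproduct $F_i\mapsto F_i\otimes K_i+1\otimes F_i$. The functor in (c) is the categorical form of the quasi-$R$-matrix $\sum b^*\otimes b$.

Parts (a)-(c) are proved in Sections \ref{sec:open}-\ref{sec:tensor}, and part (d) in Section \ref{sec:KM}.

\begin{ex}
Let $\gen=\mathfrak{sl}_2$ and let $V$ be the vector 2-representation. So $V_1$ and $V_{-1}$ are copies of $\Perf(\k)$, with generators $v$ and $Fv$, and $x=0$. The category $(V\otimes V)_0$ is generated by the exceptional objects $A=\Delta(v\boxtimes Fv)$ and $B=\Delta(Fv\boxtimes v)$. Part (c) gives a triangle
\[
B\lra J(Fv\boxtimes v)\lra A\otimes\bigl(\k\otimes^L_{\k[x]}\k\bigr).
\]
There are no maps from $A$ to the middle term, so $\on{RHom}(A,B)=\k\oplus\k[-1]$. We obtain the derived category of sheaves on $\mathbb P^1$ constructible for the Bruhat cells. For $\k=\mathbb C$ this is the derived principal block of the category $\mathcal O$ of $\mathfrak{sl}_2$.
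\end{ex}

\section{The open Bruhat orbit}\label{sec:open}

From now on $\Xc$, $\Yc$ and their variants denote categories of the form $\Ac^{[n]}$.

\paragraph{The leading term.} For $M\in\Mod(\Xc)$, let
\[
\Phi_M:\Mod(\Ac)\lra\Mod(\Xc)
\]
be the colimit-preserving functor taking a word $v$ to $F_vM$. Consider the decomposition \eqref{eq:F} of $(F_vM)(cu)$. The summands in which $S$ contains all the letters of $c$ add up to $\Phi_M(L_cv)(u)$. Projection to these summands is a map
\be\label{eq:lambda}
\lambda_c:L_c\Phi_M(v)\lra\Phi_M(L_cv).
\ee

For $M=m$ representable, $\lambda_c$ kills the basis elements of $\Hom(cu,mv)$ in which a strand from $c$ ends in $m$. On the remaining ones it is given by
\be\label{eq:lambda-formula}
(1_m\otimes\xi)(\psi_{c,m}\otimes1_{v'})(1_c\otimes g)\ \longmapsto\ \xi\otimes g,\qquad g:u\to mv',\quad\xi:cv'\to v.
\ee
So it is the projection to the top quotient of the Mackey filtration, restricted to triangular diagrams. By \eqref{eq:mackey}, it is natural in $c,u,m,v$. Hence $\lambda_c$ is a natural transformation $L_c\Phi_M\to\Phi_ML_c$, natural also in $c$ and $M$.

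When $|c|=|v|=\gamma$, the target of \eqref{eq:lambda} is $\Hom(c,v)\otimes M$. This case gives natural transformations
\[
\tr:L_\gamma F_\gamma\lra\Id,\qquad\text{in particular}\quad \tr:L_iF_i\lra\Id[x].
\]
For one-letter words the Mackey filtration is the exact sequence
\be\label{eq:LF}
0\lra F_jL_i\lra L_iF_j\buildrel\tr\over\lra\delta_{ij}\Id[x]\lra0,
\ee
whose first arrow is the mate of $L_iR_j=R_jL_i$.

\begin{lem}\label{lem:lambda}
\begin{enumerate}
\item[(a)] We have $\lambda_{cd}=\lambda_d\lambda_c$.
\item[(b)] The map $\lambda_c$ commutes with adding vertical strands on the right of $u$ and $v$.
\item[(c)] Let $|c|=|v_2|$. The composition
\[
L_cF_{v_1v_2}M\buildrel\lambda_c\over\lra\Phi_M(L_c(v_1v_2))\buildrel\Phi_M(\tr)\over\lra\Hom(c,v_2)\otimes F_{v_1}M
\]
is the map $\tr$ of the module $F_{v_1}M$.
\end{enumerate}
\end{lem}

\Proof Parts (a) and (b) are immediate from the description of $\lambda_c$ as a projection. In (c) we may take $M=m$. Both maps kill the span of the basis elements in which some strand from $c$ ends outside $v_2$. This is a lower set, so we may test it on the basis given by \eqref{eq:F}. On the top quotient the maps agree by \eqref{eq:lambda-formula}, because $\psi_{c,mv_1}=(1\otimes\psi_{c,v_1})(\psi_{c,m}\otimes1)$. \qed

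\paragraph{Second adjointness.} For $\Xc=\Ac$ the next statement is due to Lauda and Vazirani \cite{LV}.

\begin{prop}\label{prop:second}
The map $\tr$ is the counit of an adjunction $L_\gamma\dashv F_\gamma$.
\end{prop}

\Proof It suffices to show that $(F_\gamma N)(m)\to\Hom(L_\gamma m,N)$ is bijective for $m\in\Xc$. By \eqref{eq:shuffle}, both sides are equal to $\bigoplus_SN(m_S,m\setminus S)$, the sum over $S$ with $|m_S|=\gamma$. The $(S,T)$ matrix element of the map is the action of $\tr(D_SD'_T)$.

Suppose that $m$ has $k$ letters and $S$ has $r$. Let $\ell(S)$ be the number of crossings in $D'_S$. Then $D_SD'_T$ has $r(k-r)-\ell(S)+\ell(T)$ crossings. The top double coset has a unique shortest element, the crossing of the two words, and its length is $r(k-r)$. For $S=T$ our product is this element, so the matrix element is the identity. For $S\ne T$ it vanishes unless $\ell(T)>\ell(S)$. So the matrix is unitriangular. \qed

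\paragraph{Induction on $\Xc|\Yc$.} Let $\gr:\Mod(\Xc|\Yc)\to\Mod(\Xc\otimes\Yc)$ be the functor forgetting $\theta$. A superscript $\Xc$ or $\Yc$ indicates the factor on which a functor acts. Thus $\theta_c$ is a map $L_c^\Yc\gr\to R_c^\Xc\gr$.

\begin{prop}\label{prop:ab}
There is an exact sequence, compatible with the dot on $F_i$,
\be\label{eq:ab}
0\lra F_i^\Yc\gr M\buildrel b\over\lra\gr F_iM\buildrel a\over\lra F_i^\Xc\gr M\lra0,
\ee
in which $b$ is the mate of $\gr R_i=R_i^\Yc\gr$. It has the following properties.
\begin{enumerate}
\item[(a)] The composition
\[
L_i^\Yc F_i^\Yc\gr M\buildrel b\over\lra L_i^\Yc\gr F_iM\buildrel\theta\over\lra R_i^\Xc\gr F_iM\buildrel a\over\lra R_i^\Xc F_i^\Xc\gr M
\]
is equal to $\eta^\Xc\circ\tr^\Yc$.
\item[(b)] A morphism out of $\gr F_iM$ is determined by its compositions with $b$ and with $\theta b$.
\item[(c)] The map $\tr:L_iF_iM\to M[x]$ for $\Xc|\Yc$ is equal to $\tr^\Xc\circ L_i^\Xc(a)$.
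\end{enumerate}
\end{prop}

\Proof In the decomposition \eqref{eq:F} of $(F_iM)(u_1|u_2)$, the set $S$ consists of one letter. The summands with this letter in $u_2$ form the image of $b$. The others are identified with $(F_i^\Xc\gr M)(u_1,u_2)$ by
\be\label{eq:a}
(h\otimes1_i)(1\otimes\psi_{i,u_2})(g\otimes1_{u_2})\ \longmapsto\ h\otimes g,\qquad g:u_1\to u_1'i,\quad h\in M(u'_1|u_2).
\ee
This defines $a$. By \eqref{eq:mackey}, it is natural and the formula holds for all $g$.

The left side of \eqref{eq:a} is obtained by applying $g$ to $\theta b(h\otimes\psi_{i,u_2})$. This proves (b). It also proves (a) on the elements $h\otimes\psi_{i,u_2}$ and their multiples by dots. By \eqref{eq:LF}, it remains to check (a) on the image of $F_i^\Yc L_i^\Yc$. There the last strand comes from $u_2$, so $\theta b$ lands in the image of $b$, and both sides vanish.

In (c), both sides vanish on the diagrams whose first strand does not end in the last position. Both take $(h\otimes x^k)\psi_{i,u_1u_2}$ to $hx^k$. \qed

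\vskip .2cm

By induction on $n$, the sequence \eqref{eq:ab} shows that $F_i$ preserves $\Tc_n$.

\section{Bruhat functors}\label{sec:BF}

\paragraph{The definition.}

\begin{Defi}
A {\em Bruhat functor} from $\Xc$ to $\Xc'$ is a colimit-preserving $\k$-linear functor $\Phi:\Mod(\Xc)\to\Mod(\Xc')$, with transformations
\[
\lambda_c:L_c\Phi\lra\Phi L_c,\qquad\rho_c:\Phi R_c\lra R_c\Phi,
\]
natural in $c\in\Ac$, which satisfy the conditions:
\begin{itemize}
\item[(BF1)] They are transitive: $\lambda_\emptyset=\rho_\emptyset=\Id$, $\lambda_{cd}=\lambda_d\lambda_c$ and $\rho_{cd}=\rho_d\rho_c$.
\item[(BF2)] They commute: the two resulting maps $L_c\Phi R_d\to R_d\Phi L_c$ are equal.
\item[(BF3)] The mate $\varphi_i:F_i\Phi\to\Phi F_i$ of $\rho_i$ is invertible, and the composition
\[
L_iF_i\Phi\buildrel\varphi_i\over\lra L_i\Phi F_i\buildrel\lambda_i\over\lra\Phi L_iF_i\buildrel\Phi(\tr)\over\lra\Phi[x]
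\]
is equal to $\tr$.
\end{itemize}
Morphisms of Bruhat functors are transformations commuting with $\lambda$ and $\rho$.
\end{Defi}

A composition of Bruhat functors is clearly a Bruhat functor. The functor $\Phi_M$ commutes with the $F_c$, and this gives it maps $\rho_c$. Together with the maps \eqref{eq:lambda}, they make it a Bruhat functor. Indeed, the three parts of Lemma \ref{lem:lambda} give the three axioms.

\begin{prop}\label{prop:free}
The assignment $M\mapsto\Phi_M$ is an equivalence from $\Mod(\Xc)$ to the category of Bruhat functors from $\Ac$ to $\Xc$.
\end{prop}

\Proof Let $\Phi$ be a Bruhat functor and $M=\Phi(\emptyset)$. The mates of the $\rho_v$ give isomorphisms $F_vM\to\Phi(v)$, natural in $v$ and compatible with $\rho$. A transformation compatible with $\rho$ is determined by its value at $\emptyset$. Since \eqref{eq:lambda} is natural in $M$, it remains to prove that $\lambda$ is unique. By (BF1) it suffices to consider $\lambda_i$.

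Let $d_v:L_iF_vM\to\Phi(L_iv)$ be the difference of two choices. We have $d_\emptyset=0$, because $L_i\emptyset=0$. Suppose that $d_v=0$. By (BF2), the map $d_{vj}$ vanishes on the submodule $F_jL_iF_vM$ of $L_iF_jF_vM$. By \eqref{eq:LF} this finishes the case $j\ne i$.

For $j=i$, the map $d_{vi}$ factors through $(F_vM)[x]$. By (BF3) it takes values in the kernel of $\Phi(\tr)$. The sequence \eqref{eq:LF} splits on the projective module $v$, so this kernel is $F_i\Phi(L_iv)$. We get a map
\[
(F_vM)[x]\lra F_i\Phi(L_iv).
\]
It commutes with the dot $x$ on $L_i$ and with the dot $x'$ on the last letter of $vi$. On the source, $x'-x=0$. On the target, $x'-x$ is injective. Indeed, by \eqref{eq:F} the values of the target are spaces of polynomials in $x'$, and $x$ acts on the coefficients. So $d_{vi}=0$. \qed

\paragraph{Juxtaposition.} Let $\Phi$ and $\Psi$ be Bruhat functors from $\Xc$ to $\Xc'$ and from $\Yc$ to $\Yc'$. Put $H=\Phi\boxtimes\Psi$. For $M\in\Mod(\Xc|\Yc)$, define $(\Phi|\Psi)M$ to be the module $H\gr M$ with the structure maps
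\be\label{eq:theta'}
L_c^{\Yc'}H\gr M\buildrel\lambda^\Psi\over\lra HL_c^\Yc\gr M\buildrel H\theta\over\lra HR_c^\Xc\gr M\buildrel\rho^\Phi\over\lra R_c^{\Xc'}H\gr M.
\ee
They are transitive by (BF1). We equip $\Phi|\Psi$ with the two transformations not yet used, namely $\lambda=\lambda^\Phi$ and $\rho=\rho^\Psi$. By (BF2) these commute with \eqref{eq:theta'}.

\begin{prop}\label{prop:juxt}
$\Phi|\Psi$ is a Bruhat functor from $\Xc|\Yc$ to $\Xc'|\Yc'$.
\end{prop}

\Proof Axiom (BF1) is inherited. Axiom (BF2) holds because $\lambda$ and $\rho$ act on different factors. Let $\varphi$ be the mate of $\rho_i$ for $\Phi|\Psi$. We claim that it respects the sequence \eqref{eq:ab}:
\be\label{eq:phi-ab}
\varphi\circ b=H(b)\circ\varphi^\Psi,\qquad H(a)\circ\varphi=\varphi^\Phi\circ a.
\ee
The first equality holds because both sides are mates of $\rho_i^\Psi$. It implies that both sides of the second one vanish on the image of $b$. By Proposition \ref{prop:ab}(b), it remains to compose them with $\theta b$. Omitting the functors $L_i$ and $R_i$ from the notation, we find
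\begin{align*}
H(a)\,\varphi\,\theta\,b&=H(a)\,\theta\,\varphi\,b&&\text{as $\varphi$ is a map of modules,}\\
&=\rho^\Phi\,H(a\theta b)\,\lambda^\Psi\varphi^\Psi&&\text{by \eqref{eq:theta'} and the first equality,}\\
&=\rho^\Phi\,H(\eta)\,H(\tr)\,\lambda^\Psi\varphi^\Psi&&\text{by Proposition \ref{prop:ab}(a),}\\
&=\rho^\Phi\,H(\eta)\,\tr&&\text{by (BF3) for $\Psi$,}\\
&=\varphi^\Phi\,\eta\,\tr=\varphi^\Phi\,a\,\theta\,b&&\text{by the definition of $\varphi^\Phi$ and \ref{prop:ab}(a).}
\end{align*}
This proves \eqref{eq:phi-ab}.

If $M$ is representable, then $\gr M$ is projective by \eqref{eq:bar} and \eqref{eq:shuffle}. So \eqref{eq:ab} splits, and stays exact after applying $H$. The five lemma shows that $\varphi$ is invertible on representable modules, and hence on all modules. Finally, Proposition \ref{prop:ab}(c), the equalities \eqref{eq:phi-ab} and (BF3) for $\Phi$ give
\[
H(\tr)\,\lambda\,\varphi=H(\tr^\Xc)\,\lambda^\Phi\,H(a)\,\varphi=H(\tr^\Xc)\,\lambda^\Phi\varphi^\Phi\,a=\tr^{\Xc'}a=\tr.\qquad\qed
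\]

\paragraph{The operad.} Juxtaposition is associative and compatible with composition. On underlying modules, the required isomorphisms are the canonical ones for external tensor products of functors. They respect \eqref{eq:theta'}. They satisfy the usual coherence axioms because $\gr$ is faithful.

So the categories of Bruhat functors from $\Ac$ to the $\Ac^{[n]}$ form a planar operad, the coendomorphism operad of $\Ac$. By Proposition \ref{prop:free}, we can write its composition as
\be\label{eq:operad}
\Tc_n\times\Tc_{p_1}\times\cdots\times\Tc_{p_n}\lra\Tc_{p_1+\cdots+p_n},\qquad(M;M_1,\dots,M_n)\mapsto(\Phi_{M_1}|\cdots|\Phi_{M_n})M.
\ee
As a module over $\bigotimes\Ac^{[p_t]}$, the right side is a direct summand of a finite sum of modules $\boxtimes_tF_{v_t}M_t$. So it is indeed admissible. It is exact in each $M_t$ because the $F_v$ are exact. It is exact in $M$ because exact sequences in $\Tc_n$ split over $\Ac^{\otimes n}$.

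We colour this operad by weights. Label the blocks of $\Ac^{[n]}$ by $\nu_1,\dots,\nu_n\in\Lambda$, and give an object $m$ the weight $\sum\nu_t-|m|$. Let $\Tc(\mu;\nu_1,\dots,\nu_n)$ consist of the admissible modules supported in weight $\mu$. The composition \eqref{eq:operad} respects the colours. Passing to derived categories as in \S A1, we get a $\Lambda$-coloured planar operad in $\Cat$. We denote its $n$-ary part by $T_n$.

The unary part $T_1$ is the category with objects $\mu\in\Lambda$ and morphism categories $\Perf\Ac(\nu-\mu)$. Its modules are the 2-representations of $\nen$. The part $T_n$ carries $n+1$ commuting actions of $T_1$. The {\em outer} action is by the functors $F_c$. The {\em $t$th inner} action is by the functors $\Id|\cdots|\Phi_c|\cdots|\Id$.

\begin{rem}\label{rem:graded}
In the graded setting, put $\deg x=(\alpha_i,\alpha_i)$ and $\deg\psi=-(\alpha_i,\alpha_j)$ as usual. Give the passage of a word $c$ into the $t$th block the degree $(|c|,\nu_t)$, and raise the degrees in $L_c$ by $(|c|,\nu_1)$. The contributions of $\psi_{c,m}$ and of this shift in \eqref{eq:lambda-formula} add up to $(|c|,\mu)$, where $\mu$ is the weight of $m$. This is the shift in $L_cv$ for the label $\mu$. So $\lambda$, $\rho$ and $\theta$ have degree $0$, and the operad is graded. The rest of the construction is unchanged. Conditions (KM0-2) can be checked after forgetting the grading.
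\end{rem}

\section{Construction of the tensor product}\label{sec:tensor}

\paragraph{The definition.} For $V,V'\in\Rep(\nen)$ we put
\be\label{eq:tensor}
V\otimes V'=(V\boxtimes V')\otimes_{T_1\boxtimes T_1}T_2.
\ee
The relative tensor product uses the two inner actions. The outer action makes $V\otimes V'$ a 2-representation.

The functor $\gr:\Mod(\Xc|\Yc)\to\Mod(\Xc\otimes\Yc)$ has a left adjoint $P$ and a right adjoint $J$. Formula \eqref{eq:bar} computes $\gr P$. The right adjoint of $\gr P$ is $\gr J$, and Proposition \ref{prop:second} computes it:
\be\label{eq:PJ}
\gr P=\bigoplus_\gamma F_\gamma^\Xc L_\gamma^\Yc,\qquad\gr J=\bigoplus_\gamma F_\gamma^\Yc R_\gamma^\Xc.
\ee
The sums are finite on each layer. So $P$ and $J$ are exact. The functor $P$ preserves admissible modules, and so does $J$ when $\Xc=\Ac$.

\begin{lem}\label{lem:PJ}
Let $\Phi$ and $\Psi$ be Bruhat functors with source $\Ac$. Then the mates
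\[
P\circ(\Phi\boxtimes\Id)\lra(\Phi|\Id)\circ P,\qquad(\Id|\Psi)\circ J\lra J\circ(\Id\boxtimes\Psi)
\]
are invertible.
\end{lem}

\Proof We apply $\gr$ and use \eqref{eq:theta'}. On the $\gamma$th summand of \eqref{eq:PJ}, the first map is induced by $\varphi:F_\gamma\Phi\to\Phi F_\gamma$, which is invertible.

The $\gamma$th component of a morphism $M\to JN$ is adjoint to the composition of $\theta:L_\gamma\gr M\to R_\gamma\gr M$ with $R_\gamma\gr M\to R_\gamma N$. So the second map is induced by the mate $\chi:\Psi F_\gamma\to F_\gamma\Psi$ of $\lambda$ for the adjunction $L_\gamma\dashv F_\gamma$. This mate is characterized by $\tr\circ L_\gamma(\chi)=\Psi(\tr)\circ\lambda$. By Proposition \ref{prop:free} and Lemma \ref{lem:lambda}(c), we get $\chi=\varphi^{-1}$. \qed

\paragraph{Associativity.}

\begin{prop}\label{prop:segal}
For $p,q\ge1$, the operad composition is an equivalence
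\[
(T_p\boxtimes T_q)\otimes_{T_1\boxtimes T_1}T_2\lra T_{p+q}.
\]
\end{prop}

\Proof We factor it into two steps,
\[
\Xi:T_q\otimes_{T_1}T_2\lra T_{1+q},\qquad\Xi':T_p\otimes_{T_1}T_{1+q}\lra T_{p+q}.
\]
The first uses the second inner action, and the second uses the first inner action.

By Lemma \ref{lem:PJ}, the adjunction $\gr\dashv J$ between $T_2$ and $T_1\boxtimes T_1$ is linear for the second inner action. By \S A2 it induces an adjunction $\gr'\dashv J'$ between the source of $\Xi$ and $T_1\boxtimes T_q$. By construction $\gr\circ\,\Xi=\gr'$, where $\gr$ now refers to $\Ac|\Ac^{[q]}$. The mate $\Xi J'\to J$ is invertible on pure tensors by Lemma \ref{lem:PJ}, and hence everywhere. Therefore
\[
\Hom(M,J'N)=\Hom(\gr'M,N)=\Hom(\Xi M,JN)=\Hom(\Xi M,\Xi J'N).
\]

The image of $J$ generates $T_{1+q}$, for every $q$. Indeed, if $M$ lies in one layer, then \eqref{eq:PJ} shows that $M\to J\gr M$ is injective and that its cokernel is admissible with a shorter first block. The case $q=1$ shows that the image of $J'$ generates the source of $\Xi$. So $\Xi$ is an equivalence.

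The argument for $\Xi'$ is the same, with $P\dashv\gr$ in place of $\gr\dashv J$. This adjunction is linear for the first inner action by Lemma \ref{lem:PJ}. The image of $P$ generates because it contains the representable modules. \qed

\vskip .2cm

By Proposition \ref{prop:day}, the product \eqref{eq:tensor} extends to a non-unital monoidal structure on $\Rep(\nen)$. Its $n$-fold product is given by $T_n$.

\paragraph{The semiorthogonal decomposition.} Let $\Delta:\Mod(\Ac\otimes\Ac)\to\Mod(\Ac|\Ac)$ equip a module with the maps $\theta_c=0$ for $c\ne\emptyset$. The functors $\Delta$ and $\gr$ are linear for both inner actions, and $\gr\Delta=\Id$. So they induce functors between $V\boxtimes V'$ and $V\otimes V'$, which we denote by the same letters. Every admissible module is filtered by its layers. So the image of $\Delta$ generates.

For $M\in\Tc(\mu';\nu_1,\nu_2)$, let $M_{\le\mu}$ be the part of $M$ supported on the objects $u_1|u_2$ with $\nu_1-|u_1|\le\mu$. It is a submodule. The exact functor $M\mapsto M_{\le\mu}$ is right adjoint to the inclusion of the modules with $M=M_{\le\mu}$. On such modules, the component of $\gr$ with $\nu_1-|u_1|=\mu$ is left adjoint to $\Delta$, with invertible counit.

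Both adjunctions are linear for the inner actions, since these actions preserve the weight $\nu_1-|u_1|$. So they pass to $V\otimes V'$. This gives the full faithfulness and the vanishing in Theorem \ref{thm:main}(b).

The triangle \eqref{eq:coproduct} is obtained by tensoring $v\boxtimes v'$ with the exact sequence
\[
0\lra\Delta(i\boxtimes\emptyset)\lra(\emptyset|i)\lra\Delta(\emptyset\boxtimes i)\lra0
\]
in $\Tc_2$. This proves part (b).

By \eqref{eq:phi-ab}, the sequence \eqref{eq:ab} is linear for both inner actions. So it gives a triangle on $V\otimes V'$. Passing to right adjoints, we get a triangle compatible with the dots:
\be\label{eq:EJ}
J(E_iv\boxtimes v')\lra E_iJ(v\boxtimes v')\lra J(v\boxtimes E_iv').
\ee

\paragraph{The unit.} We write $\Ac$ also for the regular 2-representation $\Perf(\Ac)$, with $\emptyset$ in weight $0$. Then $\mathbf 1$ is the quotient of $\Ac$ by the subcategory generated by the nonempty words. So tensoring $T_2$ with $\mathbf 1$ over the second inner action kills precisely the layers with nonempty second block. The functor $M\mapsto M(-|\emptyset)$ identifies the quotient with $T_1$.

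This functor is linear for the first inner action. The maps
\[
F_c\bigl(M(-|\emptyset)\bigr)\lra F_c\bigl((F_cM)(-|c)\bigr)\lra(F_cM)(-|\emptyset),
\]
given by the unit and the mate of $\theta_c$, are natural and transitive in $c$. They are compatible with the first inner action by \eqref{eq:theta'}. For $M=u|v$ their composition is the identity of the word $uvc$. So our identification is also linear for the outer action, and $-\otimes\mathbf 1\simeq\Id$.

In the same way, $M\mapsto M(\emptyset|-)$ identifies with $T_1$ the quotient by the layers with nonempty first block. It commutes with the $F_c$ through the mates of $\gr R_c=R_c^\Yc\gr$, which are invertible on these layers by \eqref{eq:ab}. So $\mathbf 1\otimes-\simeq\Id$.

Thus $\mathbf 1$ is a quasi-unit. A non-unital monoidal structure with a quasi-unit extends uniquely to a monoidal structure \cite[\S 5.4.3]{HA}. This proves part (a).

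\paragraph{The gluing.} The adjunction $P\dashv\gr$ is linear for the first inner action, so it passes to $V\otimes\Ac$. There we have $\gr P=\bigoplus F_\gamma^VL_\gamma$. The image of $P$ generates, so $\gr$ is conservative on ind-objects. As in \eqref{eq:PJ}, we get $\gr J=\bigoplus F_\gamma E^V_\gamma$.

The proof of Lemma \ref{lem:PJ} applies with $E_\gamma^V$ in place of $R_\gamma^\Xc$. It shows that the adjunction $\gr\dashv J$ on $\wh{V\otimes\Ac}$ is linear for the second inner action. So this adjunction passes to $V\otimes V'$, together with the formula for $\gr J$. This proves part (c). \qed

\vskip .2cm

For $M\in\wh{V\otimes\Ac}$ and $v'\in\wh{V'}$, we denote by $M\odot v'\in\wh{V\otimes V'}$ their pure tensor over the second inner action. Here the label of $\Ac$ is moved to the weight of $v'$. This operation is natural in $V'$, and
\be\label{eq:odot}
F_i(M\odot v')=F_iM\odot v',\qquad J(v\boxtimes c)\odot v'=J(v\boxtimes F_cv').
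\ee

\section{The Kac-Moody relations}\label{sec:KM}

We now prove part (d) of Theorem \ref{thm:main}. We first restate (KM2) as a condition on a lattice in $v[x^{\pm1}]$. We then show that these lattices multiply under tensor products. This is analogous to the multiplicativity of the generating series of bubbles in \cite{BSW}.

\paragraph{The relations in terms of $V\otimes\Ac$.} Let $V$ satisfy (KM0). For $M\in\wh{V\otimes\Ac}$, we regard $\gr M$ as a family of objects $M_u\in\wh V$, contravariant in the word $u$. The structure maps are $\theta:M_{cu}\to E_cM_u$. As we have seen, $M\mapsto M_\emptyset$ is a morphism of 2-representations.

The adjunction $F_i\dashv R_i$ on $\Mod(\Ac|\Ac)$ is linear for the first inner action. So it passes to $V\otimes\Ac$, together with \eqref{eq:boson}:
\be\label{eq:boson-V}
(E_iM)_u=M_{ui},\qquad(\sigma,\eta):F_jE_iM\oplus\delta_{ij}M[x]\buildrel\simeq\over\lra E_iF_jM.
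\ee

The right adjoint of $M\mapsto M_\emptyset$ is $Gv=J(v\boxtimes\emptyset)$, and $(Gv)_u=E_uv$. So $G$ is fully faithful and commutes with the $E_i$. Let $\Pi M$ be the fiber of the unit $M\to G(M_\emptyset)$. The functor $\Pi$ kills the image of $G$, and fixes the objects with $M_\emptyset=0$. We put
\[
\Kc_jv=\Pi F_jGv,\qquad K_jv=(\Kc_jv)_j,\qquad N_jv=(F_jGv)_j.
\]
By \eqref{eq:boson-V} we have $(F_jGv)_i=F_jE_iv\oplus\delta_{ij}v[x]$. The object $(\Kc_jv)_i$ is the fiber of the map $(\sigma,\eta)$ from this sum to $E_iF_jv$. Therefore
\be\label{eq:KM1}
\text{(KM1) holds at }v\quad\Longleftrightarrow\quad(\Kc_jv)_i=0\ \text{ for all }i\ne j.
\ee

The dot on the subscript $j$ makes $K_jv$ and $N_jv$ into $\k[x]$-modules. The summand $v[x]$ is a submodule of $N_jv$, and the quotient $F_jE_jv$ is $x$-torsion by (KM0). So inverting $x$ gives a map
\[
o:N_jv\lra v[x^{\pm1}].
\]
We use the same letter for its restriction to $K_jv$.

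\begin{lem}\label{lem:lattice}
Let $v\in\wh V_\mu$ and $n=\langle h_j,\mu\rangle$. Then (KM2) holds at $v$ if and only if $o$ induces an isomorphism
\[
K_jv\lra v[x^{\pm1}]\big/x^{n-1}v[x^{-1}].
\]
This holds if and only if there is a $\k[x]$-linear isomorphism $t:v[x]\to K_jv$ such that $ot$ is $x^n$ plus terms of lower degree.
\end{lem}

\Proof The relation $\psi x_2=x_1\psi-1$ gives $x\sigma=\sigma x-\eta\eps$, with the dots on $E_j$. So on the summand $F_jE_jv$ of $N_jv$ we have
\[
o=-\sum_{k\ge0}x^{-k-1}\,\eps x^k.
\]
This identity is understood after applying $\Hom^*(w,-)$ for $w\in V$, where the sum is finite on each element.

The map in the statement is invertible if and only if the map
\[
F_jE_jv\oplus v[x]\lra E_jF_jv\oplus\bigoplus_{k\ge n}vx^k
\]
with components $(\sigma,\eta)$ and $o$ is invertible. We cancel the summands $vx^k$ with $k\ge\max(n,0)$ on both sides. What remains is the map in (KM2), up to signs.

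If the condition holds, we define $t$ by lifting $x^n$. For any $\k[x]$-linear $t$ with $ot=x^n+\cdots$, the composition $v[x]\to\bigoplus_{k\ge n}vx^k$ is unitriangular, hence invertible. This proves the second equivalence. \qed

\paragraph{The structure of $\Kc_j$.} In this paragraph $V$ is a nilpotent 2-representation of $\gen$. For any $M$, the object $(\Pi E_iM)_j$ is the fiber of $\theta:M_{ji}\to E_jM_i$. We have the natural map
\[
s_M:(\Pi E_iM)_j\lra M_{ji}\buildrel\psi\over\lra M_{ij}\buildrel\theta\over\lra E_iM_j.
\]
Since $\Pi$ kills the image of $G$, the isomorphism \eqref{eq:boson-V} gives
\be\label{eq:PiE}
\Pi E_i\Kc_jv=\Pi E_iF_jGv=\Kc_jE_iv.
\ee

\begin{lem}\label{lem:slide}
For $M=\Kc_jv$, the map $s_M:K_jE_iv\to E_iK_jv$ is invertible.
\end{lem}

\Proof Fix $w\in V$, and put $H=\Hom^*(w,E_iv)$ and $H'=\Hom^*(w,(F_jGv)_{ji})$. The dot on $E_i$ is a nilpotent operator $y$ on $H$. The unit of $F_j\dashv E_j$ gives a map $\iota:E_iv=(Gv)_i\to(F_jGv)_{ij}$.

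By \eqref{eq:boson-V}, the object $(F_jGv)_{ji}$ is the sum of $N_jE_iv$ and an $x_1$-torsion object. So the map $o$ for $E_iv$ defines $o_1:H'\to H[x^{\pm1}]$, which is the localization at $x_1=x$. Since $\sigma$ is the mate of $\psi$, it is normalized by $o_1(\psi\iota h)=h$.

On $\Hom^*(w,(F_jGv)_{ij})$ we have the map $o_2=E_i(o)\circ\theta$, with values in $H[x^{\pm1}]$. It takes $x_1$ to $y$ and $x_2$ to $x$, and $o_2(\iota h)=h$. We claim that on the image of $\Hom^*(w,K_jE_iv)$ in $H'$ we have
\be\label{eq:slide}
o_2\psi=f\cdot o_1,\qquad f=\begin{cases}Q_{ji}(x,y),&i\ne j,\\-(x-y)^{-2},&i=j.\end{cases}
\ee

If $i\ne j$, then $o_2\psi$ takes $x_1$ to $x$. So it factors through $o_1$, and $o_2(\psi^2\iota h)=Q_{ji}(x,y)h$ proves the claim.

If $i=j$, we use $\phi=(x_1-x_2)\psi-1$. It exchanges $x_1$ and $x_2$, and $\phi\psi=-\psi$. The element $\phi\iota h$ is $x_2$-torsion, so $o_2$ kills it. This gives $o_2(\psi\iota h)=(y-x)^{-1}h$. Next, $o_2\phi$ factors through $o_1$, and evaluation on $\psi\iota h$ gives $o_2\phi=(x-y)^{-1}o_1$. On the kernel of $\theta$ we have $o_2=0$, so there $o_2\phi=(y-x)\,o_2\psi$. This proves \eqref{eq:slide}.

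In both cases $f$ is $x^{-a_{ji}}$ times an automorphism of $H[x^{-1}]$. Let $n=\langle h_j,\wt v\rangle$. Then $f$ induces an isomorphism
\[
H[x^{\pm1}]\big/x^{n+a_{ji}-1}H[x^{-1}]\lra H[x^{\pm1}]\big/x^{n-1}H[x^{-1}].
\]
By Lemma \ref{lem:lattice} for $E_iv$ and for $v$, this map is $\Hom^*(w,s_M)$. \qed

\begin{prop}\label{prop:cofree}
For $v\in\wh V$, the unit $\Kc_jv\to J(K_jv)$ is invertible. Hence a choice of $t$ as in Lemma \ref{lem:lattice} gives a triangle
\be\label{eq:FG}
J(v\boxtimes j)\lra F_jGv\lra GF_jv.
\ee
\end{prop}

\Proof Let $N$ be a $\k[x]$-module in $\wh V$, placed at the word $j$. Then $(JN)_u=0$ unless $u$ contains $j$. By \eqref{eq:EJ} we have $\Pi E_iJN=J(E_iN)$.

Next, $s_{JN}$ is invertible. Indeed, $\Hom(w,(JN)_u)=\Hom(P(w\boxtimes u)_j,N)$. By \eqref{eq:PJ} and \eqref{eq:shuffle}, this identifies $(JN)_u$ with $\bigoplus_pE_{u\setminus p}N$, the sum over the occurrences $p$ of $j$ in $u$. The $p$th projection moves $p$ to the end of the word and then applies $\theta$. For $u=ji$ the projections are $\theta\psi$ and, if $i=j$, also $\theta$. This proves the assertion.

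We now show, for all $v$ at once, that the unit is invertible at the words of length $\le k$. For $k=1$ this follows from \eqref{eq:KM1}. Suppose it holds for some $k\ge1$. Applying $\Pi E_i$ to the unit and using \eqref{eq:PiE}, we get a map
\[
\Kc_jE_iv\lra J(E_iK_jv).
\]
It is invertible at the word $j$, by Lemma \ref{lem:slide} and the naturality of $s$. So it is isomorphic to the unit for $E_iv$, and is invertible at the words $u$ of length $\le k$. The triangle $\Pi E_iM\to E_iM\to G(M_i)$ now shows that the unit for $v$ is invertible at the words $ui$. \qed

\paragraph{Passing to the tensor product.} Let $U=V\otimes V'$. Choose a homomorphism $\on{ht}:\Lambda\to\mathbb R$ with $\on{ht}(\alpha_i)=1$. Let $U_{\ge m}$ and $U_{<m}$ be the subcategories of $\wh U$ generated under colimits by the $\Delta(V_\mu\boxtimes V')$ with $\on{ht}\mu\ge m$ and $\on{ht}\mu<m$ respectively. By part (b), $U_{\ge m}$ is the right orthogonal of $U_{<m}$.

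By \eqref{eq:coproduct}, the functor $F_i$ preserves $U_{<m}$ and takes $U_{\ge m}$ into $U_{\ge m-1}$. Hence $E_i$ preserves $U_{\ge m}$.

\begin{lem}\label{lem:test}
Let $U'$ be a second such tensor product. Let $C:\wh U\to\wh{U'}$ be a colimit-preserving functor with $C(U_{\ge m})\subset U'_{\ge m-1}$ for all $m$. If $C$ kills $J(v\boxtimes v')$ for all $v\in V$ and $v'\in V'$, then $C=0$.
\end{lem}

\Proof Let $z=v\boxtimes v'$ with $\on{ht}(\wt v)=m$. By part (b), the cone of $\Delta z\to Jz$ is right orthogonal to $U_{<m+1}$. So $C(U_{\ge m})$ lies in the subcategory generated by $C(U_{\ge m+1})$. By iteration it lies in every $U'_{\ge m'}$, and the intersection of these is zero. \qed

\vskip .2cm

\noindent{\sl Proof of Theorem \ref{thm:main}(d):} Condition (KM0) for $U$ follows from \eqref{eq:coproduct}. We apply Lemma \ref{lem:test} to the cones of the maps in (KM1-2). So it suffices to check these conditions at
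\[
u=J(v\boxtimes v')=Gv\odot v',\qquad v\in V_\mu,\quad v'\in V'_{\mu'}.
\]

We use the identification $U\otimes\Ac=V\otimes(V'\otimes\Ac)$. Under it, $M\mapsto M_\emptyset$ is induced by the same functor for $V'$, and so commutes with $\gr$. Passing to right adjoints, we get $Gu=Gv\odot Gv'$. By \eqref{eq:odot}, \eqref{eq:FG} and the definition of $\Kc_jv'$, we have triangles
\[
\begin{gathered}
Gv\odot F_jGv'\lra F_jGu\lra GF_jv\odot Gv',\\
Gv\odot\Kc_jv'\lra Gv\odot F_jGv'\lra Gv\odot GF_jv'.
\end{gathered}
\]
The two terms on the right lie in the image of $G$. The object $Gv\odot\Kc_jv'$ vanishes at the empty word. Applying $\Pi$, we obtain
\[
\Kc_ju=Gv\odot\Kc_jv'=J(v\boxtimes\Kc_jv').
\]
We apply \eqref{eq:EJ} to the right side and evaluate at the empty word. Since $(\Kc_jv')_\emptyset=0$, the first term of the triangle vanishes, and
\be\label{eq:K-tensor}
(\Kc_ju)_i=J\bigl(v\boxtimes(\Kc_jv')_i\bigr).
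\ee
By \eqref{eq:KM1}, this proves (KM1).

We check (KM2) using Lemma \ref{lem:lattice}. Let $\pi$ be the component of $\gr$ in $V_\mu\boxtimes V'_{\mu'}$. On this component $J$ is fully faithful, with left inverse $\pi$. Its image contains all sums of copies of $u$, and it contains $K_ju$ by \eqref{eq:K-tensor}. So we may check the condition after applying $\pi$.

Since $\gr$ is linear for the second inner action, we have $\gr(M\odot M')=\int^cM_c\boxtimes F_cM'$. For $F_jGu=F_jGv\odot Gv'$ this gives
\[
\pi(N_ju)=N_jv\boxtimes_{\k[x]}N_jv',\qquad\pi(K_ju)=K_jv\boxtimes_{\k[x]}K_jv'.
\]
In these tensor products, $\k[x]$ acts on the second factor by the dot on $F_j$. The remaining module structure comes from the dot on the subscript of the second factor. These two dots agree on $v'[x]\subset N_jv'$.

By the first equality in \eqref{eq:phi-ab}, the generator of $\pi(u[x])$ is the product of the generators of $v[x]$ and $v'[x]$. So $\pi(o)$ is the product of the maps $o$ for $v$ and $v'$. Let $t,t'$ be as in Lemma \ref{lem:lattice} for $v,v'$. They give an isomorphism $(v\boxtimes v')[x]\to\pi(K_ju)$. Its composition with $\pi(o)$ is
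\[
(ot)(ot')=x^{\langle h_j,\mu+\mu'\rangle}+\text{terms of lower degree}.
\]
This proves (KM2).

Finally, let $f,f'$ be strong morphisms. The functor $f\otimes f'$ commutes with $\Delta$, with $\gr$ and with the triangle \eqref{eq:ab}. It also commutes with $J$. For $f'$ this is the linearity of $J$. For $f$ it follows from the formula for $\gr J$ on $V\otimes\Ac$, where $\gr$ is conservative. By \eqref{eq:EJ}, the mate $(f\otimes f')E_i\to E_i(f\otimes f')$ is then invertible on the objects $J(v\boxtimes v')$. By Lemma \ref{lem:test}, it is invertible.

The unit $\mathbf 1$ obviously satisfies (KM0-2). The theorem is proved. \qed

\section{Further directions}\label{sec:further}

We mention three questions which are not settled here.

\paragraph{The braiding.} By Theorem \ref{thm:main}(a), $\Rep(\nen)$ has a Drinfeld center, which is an $E_2$-monoidal $\infty$-category. It is a natural candidate for the braided 2-category of \cite{CF}. We expect that 2-representations of $\gen$ lift to this center. The triangle \eqref{eq:FG} says that $F_j$ acts on the objects $J(v\boxtimes v')$ by the opposite coproduct. So the braiding $V'\otimes V\to V\otimes V'$ should take $\Delta(v'\boxtimes v)$ to $J(v\boxtimes v')$.

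\paragraph{Simple 2-representations.} For a product of cyclotomic quotients, parts (b) and (d) of Theorem \ref{thm:main} are a derived form of the axioms of \cite{LW}. We expect this product to be the perfect derived category of Webster's algebra \cite{W}.

\paragraph{Other schobers.} One can picture $T_n$ as a Fukaya category of the symmetric powers of a disk with $n+1$ stops, with coefficients in the categorical bialgebra $\Ac$. Proposition \ref{prop:segal} is then a gluing law for disks, as in \cite{MR}. It would be interesting to extend it to other surfaces, and to the factorizing families of schobers of \cite{DW}.

\appendix

\section{Stable categories and their modules}

\renewcommand{\theparagraph}{\Alph{section}\arabic{paragraph}.}

\paragraph{Derived categories.} The $\infty$-category $\Cat$ is presentably symmetric monoidal. Ind-completion takes $\boxtimes$ and colimits to the tensor product and colimits of presentable categories. In the graded setting, $\k$-linear means linear over perfect complexes of graded vector spaces.

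Passing from an additive $\k$-linear category to the idempotent completion of its category of bounded complexes is a symmetric monoidal functor to $\Cat$, see \cite{LMGRSW}. A functor of several variables which is exact in each of them takes a tuple containing an acyclic complex to an acyclic complex. So it descends, by the universal property of quotients, to the categories $D^b$.

Consequently, an operad of exact categories, with compositions exact in each variable and associative up to coherent isomorphisms, gives an operad in $\Cat$. The same applies to actions, to linear functors, and to linear natural transformations.

\paragraph{Linear adjunctions.} Consider an adjunction between colimit-preserving functors of presentable $T_1$-modules, in which one of the functors is $T_1$-linear. We call the adjunction {\em linear} if the mates of the linearity isomorphisms are invertible. In this case it is an adjunction of $T_1$-modules \cite[\S 7.3.2]{HA}. So it induces an adjunction after tensoring over $T_1$ with any module, and an invertible unit or counit stays invertible. A relative tensor product is generated by the pure tensors of generators.

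\paragraph{From operads to monoidal structures.} We use enriched Day convolution \cite{H}. If $\Pc$ is a small monoidal category enriched in $\Cat$, then the enriched presheaves on $\Pc$ have a monoidal structure $*$. It is $\Cat$-linear and preserves colimits in each variable, and the Yoneda embedding is monoidal.

\begin{prop}\label{prop:day}
Let $(T_n)_{n\ge1}$ be a coloured planar operad in $\Cat$ satisfying the conclusion of Proposition \ref{prop:segal}. Then the $T_1$-modules have a non-unital monoidal structure, $\Cat$-linear and colimit-preserving in each variable, with
\[
V_1\otimes\cdots\otimes V_n=(V_1\boxtimes\cdots\boxtimes V_n)\otimes_{T_1^{\boxtimes n}}T_n.
\]
\end{prop}

\Proof Let $\Pc$ be the monoidal envelope of the operad, with an $n$-ary operation regarded as a morphism from one colour to a sequence of $n$ colours. So the objects of $\Pc$ are finite sequences of colours. The presheaves vanishing at the empty sequence form a non-unital monoidal category under $*$.

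Let $r$ be the restriction of such presheaves to the sequences of length one. It takes values in $T_1$-modules, is $\Cat$-linear and preserves colimits. Its left adjoint $l$ and its right adjoint are Kan extensions along a full embedding, so they are fully faithful. In particular, $r$ is a localization. Evaluation on representable modules shows that $r(lV_1*\cdots*lV_n)$ is given by the formula in the statement.

The counits give a map
\[
r(lrX*lrY)\lra r(X*Y).
\]
If $X$ and $Y$ are represented by sequences of lengths $p$ and $q$, this is the map of Proposition \ref{prop:segal}. Both sides are $\Cat$-linear and preserve colimits in $X$ and in $Y$. So the map is always an equivalence. Hence the class of morphisms inverted by $r$ is stable under $*$ on either side. By \cite[Prop. 2.2.1.9]{HA}, the product descends to the localization. \qed

\end{document}
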